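\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title[Inertial manifolds in polygons]{On inertial manifolds for reaction-diffusion equations in an arbitrary polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an inertial manifold for the dissipative scalar equation
\begin{equation}\label{e0}
\partial_tu=\Delta u+f(z,u),\qquad (z,t)\in\Om\times(0,\infty),
\end{equation}
with Dirichlet or Neumann conditions and with no restriction on the size of $f$, when $\Om\subset\R^2$ is either an arbitrary polygon or a piecewise smooth domain with ergodic billiard flow. This extends the theorem of Mallet-Paret and Sell for rectangles. The proof also yields a Carleman estimate whose constant is independent of the size of the potential. As corollaries, in the same domains and for bounded continuous periodic potentials among others, we exclude superexponential decay for $\partial_tu=\Delta u+Vu$, and in the periodic case we prove that the Floquet solutions are complete.
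\end{abstract}

\maketitle

\section{Introduction}

A dissipative parabolic equation has an \emph{inertial manifold} if, after its nonlinearity has been modified outside an absorbing set, it admits a finite dimensional invariant Lipschitz manifold which attracts every orbit exponentially. Its long time dynamics is then that of an ordinary differential equation. The precise properties are listed in Theorem \ref{main}.

\medskip

The notion is due to Foias, Sell and Temam \cite{FST}. For \eqref{e0}, their construction needs a gap between consecutive eigenvalues of the Laplacian which is large compared with the Lipschitz constant of $f$. On an interval such gaps always exist. For abstract parabolic equations the condition cannot be dropped, as Eden, Kalantarov and Zelik showed in \cite{EKZ}. Dimension two is critical, since by Weyl's law the mean spacing of the eigenvalues is the constant $4\pi/|\Om|$. The square has arbitrarily large gaps for arithmetic reasons \cite{Ri}, but whether a general planar domain has them is not known.

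\medskip

In 1988 Mallet-Paret and Sell \cite{MS} found a substitute for large gaps, the principle of spatial averaging. It asks that multiplication by a function, compressed to a suitable spectral window, be close to multiplication by its mean. They verified it by lattice point arguments for all rectangles and for the cube, and Kwean \cite{Kw} added the equilateral triangle. The method has since been carried over to many other equations, see \cite{KLSZ}. In the four dimensional cube, normally hyperbolic inertial manifolds may fail to exist \cite{MSS}.

\medskip

All these verifications use an explicit formula for the spectrum. For planar domains without one, the existence of inertial manifolds for arbitrary $f$ is a long standing problem, for which we refer to the surveys \cite{Z1,Z2}. To our knowledge it has been open even for the Allen--Cahn equation in an L-shaped room or in a general triangle.

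\medskip

Our Carleman estimate is an analogue of one from unique continuation. Banerjee and Mallick \cite[Theorems 3.3 and 4.3]{BM} treat scaling critical potentials of arbitrary size for a Baouendi--Grushin operator, following Pan \cite{Pa}. They keep the Carleman parameter $s$ at a fixed distance from the spectrum, group the eigenspaces according to their distance from $s$, and estimate each group by the weighted bounds for spectral projections of Garofalo and Shen \cite{GS}. For large $s$ the potential is absorbed, whatever its size. We prove a similar estimate for $\partial_t-\Delta$ in the plane, where the critical potentials are the bounded ones. The spectrum is now unknown, so both the gap and the projection bound have to be produced by averaging over $s$. Averaging over a Carleman parameter goes back to Haberman and Tataru \cite{HT}.

\medskip

In this paper we settle the problem for every polygon, and for every piecewise smooth domain with ergodic billiard flow, such as the stadium and the Sinai billiard (Theorem \ref{main}). The key estimate, Theorem \ref{proj}, says that spatial averaging holds in these domains for almost all spectral windows. It is an off-diagonal form of quantum ergodicity in position space. Its closest predecessors are \cite{GL,ZZ} for ergodic billiards, \cite{Ze} for transition amplitudes on closed manifolds, and \cite{MR} for rational polygons. Dimension two enters because a window of fixed length contains on average a bounded number of eigenvalues, so that an averaged statement controls an operator norm. The passage from spatial averaging to a cone inequality, and from there to a manifold, is due to \cite{MS}; see also \cite{Z1,KLSZ}. We give a short complete version of it.

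\medskip

For polygons we need the fact that invariant densities of the billiard flow are uniform in position (Theorem \ref{poly}). For rational angles this follows from the theorem of Kerckhoff, Masur and Smillie \cite{KMS}. Our proof for arbitrary angles uses the angular Fourier analysis of Guillemin and Kazhdan \cite{GK}, in the form of a commutator identity of the type in \cite{PU}; on flat surfaces such analysis was developed by Forni \cite{Fo}. We also recall a 2026 preprint of OpenAI \cite{O} on the ergodicity of irrational triangles. As far as we remember it, its strategy of bounding the gradients of angular modes and then smoothing along long orbit segments is the one followed here. We could not consult that text and use no statement from it. We claim no priority for Theorem \ref{poly}, and we prove it in full.

\medskip

We close with some remarks and open problems.
\begin{itemize}
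\item[1)] We do not settle the problem for all planar domains. The disc does not satisfy Definition \ref{equi}, and it is not covered.
\item[2)] The equation has to be scalar, since the mean of a matrix potential cannot be absorbed in a scalar weight. The averaging argument also fails in dimension three.
\item[3)] The proof gives no bound for the dimension of the manifold. It would be interesting to find one under quantitative mixing assumptions.
\end{itemize}

\medskip

Section 2 collects the facts on eigenfunctions and billiards that we need. Section 3 contains the projection estimate and the Carleman estimate. The inertial manifold is constructed in Section 4. Section 5 treats decay at infinity and Floquet theory.

\section{Preliminaries}

Throughout, $\Om\subset\R^2$ is a bounded connected Lipschitz domain whose boundary is a finite union of $C^\infty$ arcs. Their endpoints are called vertices. If all the arcs are segments, $\Om$ is a \emph{polygon}; it need not be convex or simply connected. We write $\|\cdot\|$ for $L^2$ norms and operator norms, and $V_\Om=|\Om|^{-1}\int_\Om V$.

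Let $L=1-\Delta$ with the Dirichlet or the Neumann condition. Let $1\le\lambda_1\le\lambda_2\le\dots$ be its eigenvalues and $e_j$ real orthonormal eigenfunctions. The kernel of $e^{-tL}$ is bounded by $C/t$ for $0<t\le1$, see \cite[Chapter 2]{D}. Taking $t=1/\Lambda$ gives
\begin{equation}\label{weyl}
\sum_{\lambda_j\le\Lambda}e_j(z)^2\le C_0\Lambda,\qquad z\in\Om,\ \Lambda\ge1 .
\end{equation}
By \eqref{weyl} and the Cauchy--Schwarz inequality, the part of $v$ with eigenvalues above $\Lambda$ is bounded pointwise by $C\Lambda^{-1/8}\|L^{5/8}v\|$. Hence
\begin{equation}\label{comp}
\text{closed balls of } D(L^{5/8}) \text{ are compact in } L^\infty(\Om).
\end{equation}

The billiard flow on $\Om\times S^1$ preserves $dz\,d\theta$. Almost every orbit avoids vertices and tangencies and has finitely many reflections in finite time \cite[Chapter 6]{CFS}. For a function $\rho$ on phase space we denote its angular mean by $\rho_0=\frac1{2\pi}\int\rho\,d\theta$.

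\begin{defi}\label{equi}
We call $\Om$ \emph{equidistributed} if $\rho_0$ is constant almost everywhere for every $\rho\in L^\infty(\Om\times S^1)$ which is invariant under the billiard flow.
\end{defi}

A domain with ergodic billiard flow is clearly equidistributed.

\medskip

\textbf{The double of $\Om$.} Let $M$ be the connected oriented surface obtained by gluing two copies of $\Om$ along the open arcs, which form the \emph{seam}. The vertices are left out. Off the seam we use Cartesian charts. Near the seam we use
\[
y_1=\text{arc length of the nearest boundary point},\qquad y_2=\pm\big(d-\tfrac12k(y_1)d^2\big),
\]
where $d$ is the distance to the boundary, $k$ is the curvature, and the sign indicates the copy. In all these charts the area element is $dy$. The inverse metric $g^{ij}$ is smooth up to the seam from either side and equals $\delta^{ij}$ on it, so it is Lipschitz. Geodesics which cross the seam transversally project onto billiard orbits. If $\Om$ is a polygon, $M$ is flat and the charts are isometric.

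\begin{thm}\label{poly}
Every polygon is equidistributed.
\end{thm}

\begin{proof}
Lift $\rho$ to a Borel function on the unit tangent bundle $SM$, and assume $|\rho|\le1$. Norms are taken with respect to $dy\,d\theta/2\pi$. In oriented isometric charts put
\[
X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2 .
\]
These vector fields are globally defined. Their flows $\Phi_a$ and $\Psi_b$ are defined almost everywhere and preserve the measure. We have $\rho\circ\Phi_a=\rho$, and so $X\rho=0$ in the sense of distributions.

\medskip

\emph{Step 1: an identity.} Let $\Pi$ be the orthogonal projection, in each fibre, onto the modes $e^{il\theta}$ with $l=1,3,5,\dots$. It does not depend on the chart and commutes with $\partial_1,\partial_2$. Write $X=Z_++Z_-$ and $Y=i(Z_+-Z_-)$, where $Z_\pm=\frac12e^{\pm i\theta}(\partial_1\mp i\partial_2)$. The operators $Z_\pm$ shift $l$ by $\pm1$, and $Z_+Z_-=Z_-Z_+=\Delta/4$. Therefore
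\[
X\Pi Yq-Y\Pi Xq=2i\,(Z_-\Pi Z_+-Z_+\Pi Z_-)q=\tfrac i2\Delta q_0 ,
\]
since the two terms cancel on every mode except $l=0$. This holds for every $q$ with compact support in $SM$ whose $y$-derivatives of all orders lie in $L^2$. Pairing with $q$ and with $\rho$, we obtain
\begin{equation}\label{two}
\|\nabla q_0\|^2\le4\|Xq\|\,\|Yq\|,\qquad |\ip{\Delta q_0}{\rho_0}|=2|\ip{Y\Pi Xq}{\rho}| .
\end{equation}
Since $|\nabla_yq|^2=|Xq|^2+|Yq|^2$, we also have
\begin{equation}\label{three}
\|Y\Pi Xq\|\le\|\nabla_yXq\|\le\|X^2q\|+\|YXq\| .
\end{equation}

\medskip

\emph{Step 2: smoothing on long rectangles.} Let $0<\eta<1$, $0<\ep<\eta$ and $T=\eta/\ep$. Put $R_r=[-rT,rT]\times[-r\ep,r\ep]$. Let $G_r$ be the open set of those $v\in SM$ for which there is an orientation preserving local isometry $R_r\to M$ taking the vector $(1,0)$ at the origin to $v$. For $p=(a,b)\in R_r$, let $v+p=\Phi_a\Psi_bv$ be the image of the same vector at $p$. If $v\in G_r$, $r'<r$ and $p\in R_{r'}$, then $v+p\in G_{r-r'}$.

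If the orbit of $v$ stays at distance greater than $4\ep$ from the vertices for $|a|\le4T$, then $v\in G_4$ by flatness. Hence almost every $v\notin G_4$ spends time at least $\ep$, during $[-5T,5T]$, within distance $5\ep$ of the vertices. That neighbourhood has area $O(\ep^2)$. By invariance of the measure,
\begin{equation}\label{bad}
|SM\setminus G_4|\le C\ep T=C\eta .
\end{equation}

Fix $0\le\psi\in C_c^\infty((-1,1)^2)$ with integral one, and let $\psi_\ep(a,b)=(T\ep)^{-1}\psi(a/T,b/\ep)$. Define
\[
q(v)=\int\psi_\ep(p)\,(\mathbf 1_{G_3}\rho)(v+p)\,dp\quad\text{for }v\in G_1,\qquad q=0\quad\text{elsewhere}.
\]
Then $q$ vanishes outside $G_2$. So it has compact support, and it vanishes near any point outside $G_1$ when $\theta$ is kept fixed. On $G_1$, the derivatives $X$ and $Y$ fall on $\psi_\ep$. Thus $q$ is smooth in $y$, and $|X^iY^jq|\le C_{ij}T^{-i}\ep^{-j}$ everywhere.

For almost every $v\in G_4$, the function $(\mathbf 1_{G_3}\rho)(v+p)$ equals $\rho(\Psi_bv)$ for almost every $p\in R_1$, and so it does not depend on $a$. Consequently $Xq$, $X^2q$ and $YXq$ vanish almost everywhere on $G_4$. Moreover
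\[
\|q-\rho\|_{L^2(G_4)}+\ep\|Yq\|_{L^2(G_4)}\le C\omega(\ep),\qquad \omega(\ep)=\sup_{|b|\le\ep}\|\rho\circ\Psi_b-\rho\| ,
\]
and $\omega(\ep)\to0$ as $\ep\to0$. Off $G_4$ we use \eqref{bad} and the pointwise bounds. With $C$ independent of $\ep$ and $\eta$, this gives
\begin{align}
\|q-\rho\|+\ep\|Yq\|&\le C(\omega(\ep)+\eta^{1/2}),\label{q1}\\
\ep^{-1}\|Xq\|+\|X^2q\|+\|YXq\|&\le C\eta^{-1/2}.\label{q2}
\end{align}

\medskip

\emph{Step 3: two limits.} By \eqref{two}, \eqref{q1} and \eqref{q2},
\[
\|\nabla q_0\|^2\le C(1+\omega(\ep)\eta^{-1/2}).
\]
Fix $\eta$. Along a sequence $\ep\to0$, the functions $q_0$ converge weakly in $H^1(M)$ to some $\phi_\eta$, with $\|\nabla\phi_\eta\|\le C$ and $\|\phi_\eta-\rho_0\|\le C\eta^{1/2}$. It follows that $\rho_0\in H^1(M)$, and that $\phi_\eta\to\rho_0$ weakly in $H^1(M)$ as $\eta\to0$.

For fixed $\eta$, the functions $Y\Pi Xq$ are bounded in $L^2$ by \eqref{three} and \eqref{q2}. They tend to zero as distributions, because $\|Xq\|\to0$. So they tend to zero weakly in $L^2$. The second formula in \eqref{two} now gives
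\[
\ip{\nabla\phi_\eta}{\nabla\rho_0}=-\lim_{\ep\to0}\ip{\Delta q_0}{\rho_0}=0 .
\]
Letting $\eta\to0$, we get $\nabla\rho_0=0$.
\end{proof}

\section{Carleman Estimates}

For $w\ge1$, let $E_{s,w}$ be the spectral projection of $L$ onto $[s-w,s+w]$. The following bound plays the role that the weighted estimate for spherical harmonics has in \cite{BM}.

\begin{thm}\label{proj}
Let $\Om$ be equidistributed, $V\in L^\infty(\Om;\mathbb C)$ and $w\ge1$. Then
\[
\lim_{S\to\infty}\frac1S\int_S^{2S}\|E_{s,w}(V-V_\Om)E_{s,w}\|\,ds=0 .
\]
\end{thm}

\begin{proof}
\emph{Step 1: reduction.} A unit vector $u$ in the range of $E_{s,w}$ satisfies $|u|^2\le\sum_{|\lambda_j-s|\le w}e_j^2$ pointwise. For $S\ge w$, \eqref{weyl} gives
\begin{equation}\label{av}
\frac1S\int_S^{2S}\sum_{|\lambda_j-s|\le w}e_j(z)^2\,ds\le6C_0w .
\end{equation}
So the average in the theorem is at most $6C_0w\|V-V_\Om\|_{L^1}$. By linearity and density we may assume that $V\in C_c^\infty(\Om)$ is real and $V_\Om=0$.

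Suppose that the assertion fails. The operators $E_{s,w}VE_{s,w}$ are self-adjoint and piecewise constant in $s$. After replacing $V$ by $-V$ if necessary, we find $c>0$, a sequence $S\to\infty$, sets $I_S\subset[S,2S]$, and unit vectors $u_s$ in the range of $E_{s,w}$, piecewise constant in $s$, such that
\[
\mathbb E\ip{Vu_s}{u_s}\ge c,\qquad\text{where}\quad \mathbb E=\frac1S\int_{I_S}ds .
\]
Put $h=S^{-1/2}$ and $\|u\|_h=\|u\|+\|h\nabla u\|$. Extend $u_s$ and $e_j$ to $M$, as odd functions in the Dirichlet case and as even functions in the Neumann case. Then $\|u_s\|_h\le C$, and weakly on $M$
\begin{equation}\label{quasi}
(-h^2\Delta-\sigma_s)u_s=O_{L^2}(h^2),\qquad \sigma_s=h^2(s-1)\in[0,2].
\end{equation}

\medskip

\emph{Step 2: the limit measure.} We use the standard semiclassical calculus \cite[Chapters 4, 5 and 14]{Zw}. Along a subsequence there is a finite positive measure $m$ on $T^*M$ such that
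\[
\mathbb E\ip{\Op(a)u_s}{u_s}\to\int a\,dm\qquad\text{for all }a\in C_c^\infty(T^*M).
\]
It is invariant under the exchange of the two copies of $\Om$. The bound on $\|u_s\|_h$ prevents loss of mass at $|\xi|=\infty$. So, regarding $V$ as a function on the first copy,
\begin{equation}\label{contra}
\int V\,dm\ge c .
\end{equation}
For a Hilbert--Schmidt operator $A$ on $L^2(M)$ we have
\[
\mathbb E\|Au_s\|^2\le\frac1S\int_S^{2S}\sum_{|\lambda_j-s|\le w}\|Ae_j\|^2\,ds\le4wh^2\|A\|_{HS}^2 .
\]
Take $A=\Op(a)$, for which $h^2\|A\|_{HS}^2\to(2\pi)^{-2}\int|a|^2dy\,d\xi$. It follows that $m=\rho\,dy\,d\xi$ with $\rho$ bounded.

\medskip

\emph{Step 3: invariance.} Let $a$ be supported over one chart. Let $A=\Op(a)$, cut off so that its kernel has compact support in the chart. With $D_j=-i\partial_j$ and summation over repeated indices, the weak form of $\frac ih[-h^2\Delta,A]$ is
\begin{multline*}
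B(u,u')=\frac ih\Big(\ip{g^{jk}[hD_k,A]u}{hD_ju'}+\ip{[g^{jk},A]hD_ku}{hD_ju'}\\
+\ip{[hD_j,A]g^{jk}hD_ku}{u'}\Big).
\end{multline*}
Testing \eqref{quasi} with $Au_s$ and $A^*u_s$ and subtracting, we get $B(u_s,u_s)=O(h)$. Since $g^{jk}$ is Lipschitz, the kernels of $h^{-1}[hD_k,A]$ and $h^{-1}[g^{jk},A]$ are $O(h^{-2}(1+|y-y'|/h)^{-4})$. Hence $|B(u,u')|\le C\|u\|_h\|u'\|_h$.

Let $0\le\beta\le1$ be a test function in the chart, supported in a set of area at most $\delta$, and equal to one near the part of the seam met by the kernel of $A$. Testing \eqref{quasi} with $\beta^2u_s$ gives $\|\beta u_s\|_h^2\le C\|\beta u_s\|^2+O_\beta(h)$. By \eqref{av},
\[
\limsup_{h\to0}\mathbb E|B(u_s,\beta u_s)|\le C(w\delta)^{1/2}.
\]
In $B(u_s,(1-\beta)u_s)$ we may replace $g^{jk}$ by smooth functions which differ from it only very near the seam. By the off-diagonal decay of the kernels, the error tends to zero. The symbolic calculus then gives
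\[
\mathbb EB(u_s,(1-\beta)u_s)\to\int(1-\beta)\{p,a\}\,\rho\,dy\,d\xi,\qquad p=g^{jk}\xi_j\xi_k .
\]
Letting $\delta\to0$, we obtain $\int\{p,a\}\rho\,dy\,d\xi=0$. By approximation this holds for all compactly supported Lipschitz functions $a$.

Near a point with $\xi\ne0$ which lies off the seam, or at which the geodesic crosses the seam transversally, the Hamilton flow of $p$ has bi-Lipschitz flow-box coordinates. In them the density of $dy\,d\xi$ is independent of time. So $\rho$ is constant along almost every orbit in such a box. Almost every orbit is covered by such boxes, and $\rho$ is symmetric. Therefore, for almost every $r>0$, the function $(z,\theta)\mapsto\rho(z,r\theta)$ on $\Om\times S^1$ is bounded and invariant under the billiard flow. Its angular mean is constant by Definition \ref{equi}. Since $V_\Om=0$, this gives $\int V\,dm=0$, contradicting \eqref{contra}.
\end{proof}

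We now state the Carleman estimate. Put $\kappa=\min\{1,(12C_0|\Om|)^{-1}\}$.

\begin{thm}\label{carl}
Let $\Om$ be equidistributed, and let $\mathcal K$ be a compact subset of $L^\infty(\Om;\mathbb C)$. There are arbitrarily large $s$ with the following property. If $V$ is measurable on $\Om\times\R$ with $V(\cdot,t)\in\mathcal K$ for all $t$, and
\[
\varphi(t)=st-\int_0^t\re V(\cdot,\tau)_\Om\,d\tau ,
\]
then every compactly supported $v\in H^1(\R;L^2(\Om))\cap L^2(\R;D(L))$ satisfies
\begin{equation}\label{ce}
\|e^{\varphi}v\|_{L^2(\Om\times\R)}\le\frac2\kappa\,\|e^{\varphi}(\partial_t+L-V)v\|_{L^2(\Om\times\R)} .
\end{equation}
\end{thm}

\begin{rem}
In \cite{BM} the Carleman constant tends to zero as $s\to\infty$. Here the available gap has the fixed size $\kappa$. What becomes small instead is the potential, once its mean has been moved into the weight. This is why the constant in \eqref{ce} does not depend on $\mathcal K$.
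\end{rem}

We deduce \eqref{ce} from an inequality at fixed time, stated in the generality needed in Section 4.

\begin{lem}\label{cone}
Let $\Om$ and $\mathcal K$ be as in Theorem \ref{carl}. Let $K\ge1$ bound the norms of the elements of $\mathcal K$, and put $\ep=\kappa/(8K)$ and $w=12K^2/\kappa$. There are arbitrarily large $s$, outside the spectrum of $L$, for which the following holds with $J=\operatorname{sgn}(L-s)$.

Let $v\in D(L)$, $v_0=E_{s,w}v$ and $v_1=v-v_0$. Let $V\in\mathcal K$, $0\le\chi\le1$, and $r\in L^2(\Om)$ with $\|r\|\le\ep\|v_0\|+\|v_1\|$. Then
\begin{equation}\label{ft}
\re\ip{-Lv+V(\chi v_0+r)}{Jv}+(s-\chi\re V_\Om)\ip{Jv}{v}\le-\frac\kappa2\|v\|^2 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{weyl} there are at most $3C_0|\Om|S$ eigenvalues below $3S$. So the points of $[S,2S]$ within distance $\kappa$ of the spectrum have measure at most $S/2$. Apply Theorem \ref{proj} and Chebyshev's inequality to a finite $\ep/4$-net of $\mathcal K$. For every large $S$ we find $s\in[S,2S]$ such that
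\[
\operatorname{dist}(s,\{\lambda_j\})\ge\kappa,\qquad \sup_{V\in\mathcal K}\|E_{s,w}(V-V_\Om)E_{s,w}\|\le\ep .
\]
For such $s$ we have $\ip{(s-L)v}{Jv}\le-\kappa\|v_0\|^2-w\|v_1\|^2$. The rest of the left side of \eqref{ft} is the real part of
\[
\chi\ip{(V-V_\Om)v_0}{Jv_0}+\chi\ip{Vv_0}{Jv_1}-\chi V_\Om\ip{Jv_1}{v_1}+\ip{Vr}{Jv}.
\]
Its modulus is at most
\[
2K\ep\|v_0\|^2+3K\|v_0\|\,\|v_1\|+2K\|v_1\|^2\le\frac\kappa2\|v_0\|^2+\Big(\frac{9K^2}\kappa+2K\Big)\|v_1\|^2 .
\]
The choice of $w$ gives \eqref{ft}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{carl}]
Use \eqref{ft} with $\chi=1$ and $r=v_1$. For almost every $t$,
\[
\frac12\frac d{dt}\big(e^{2\varphi}\ip{Jv}{v}\big)\le e^{2\varphi}\Big(-\frac\kappa2\|v\|^2+\|(\partial_t+L-V)v\|\,\|v\|\Big).
\]
Integrate over $\R$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Inertial Manifolds}

In this section all functions are real. We assume that $f$ and $\partial_uf$ are continuous on $\overline\Om\times\R$, and that for some $R_0>0$
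\begin{equation}\label{diss}
uf(z,u)<0\qquad\text{whenever }|u|\ge R_0 .
\end{equation}
An example is $f=\mu(u-u^3)$ with any $\mu>0$. Put $\tilde f(z,u)=u+f(z,u)$, so that \eqref{e0} reads $\partial_tu+Lu=\tilde f(\cdot,u)$.

By comparison with spatially constant super- and subsolutions, every solution with bounded initial datum is global. It satisfies $|u|\le R_0$ after a time which depends only on $\|u(0)\|_{L^\infty}$. We have
\begin{equation}\label{smooth}
\|L^{3/4}e^{-tL}\|\le Ct^{-3/4}e^{-t/2}.
\end{equation}
So Duhamel's formula gives a constant $R$ such that, from one unit of time later on, the solution lies in the absorbing set
\[
\mathcal B=\{u\in D(L^{3/4}):\|L^{3/4}u\|\le R\}.
\]
The global attractor is the union of the complete trajectories which are bounded in $L^\infty(\Om)$. It is contained in $\mathcal B$. We can now state our main result.

\begin{thm}\label{main}
Let $\Om$ be a polygon or, more generally, an equidistributed domain. Let $f$ be as above and let $\gamma>0$. There exist
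\begin{itemize}
\item a bounded Lipschitz map $F:L^2(\Om)\to L^2(\Om)$ with $F(u)=\tilde f(\cdot,u)$ on $\mathcal B$,
\item an integer $n$ and a $1$-Lipschitz map $\Theta:PL^2(\Om)\to QL^2(\Om)$, where $P$ is the projection onto $e_1,\dots,e_n$ and $Q=I-P$,
\end{itemize}
such that the graph $\mathcal M$ of $\Theta$ has the following properties.
\begin{itemize}
\item[(i)] For each $t\ge0$, the time $t$ map of the equation
\begin{equation}\label{prep}
\partial_tu+Lu=F(u)
\end{equation}
takes $\mathcal M$ onto itself.
\item[(ii)] For every solution $u$ of \eqref{prep} there is a solution $\tilde u$ lying in $\mathcal M$ with
\[
\|u(t)-\tilde u(t)\|\le C(1+\|u(0)\|)e^{-\gamma t},\qquad t\ge0 .
\]
\item[(iii)] $\mathcal M$ contains the global attractor of \eqref{e0}.
\end{itemize}
\end{thm}

Every solution of \eqref{e0} with bounded initial datum solves \eqref{prep} after a finite time. So it is tracked exponentially by a solution of the ordinary differential equation $\dot p+Lp=PF(p+\Theta(p))$ in $\R^n$.

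\begin{proof}
By Theorem \ref{poly}, $\Om$ is equidistributed in either case.

\medskip

\emph{Step 1: the modified equation.} The convex set $\mathcal C=\{v:\|L^{5/8}v\|\le2R\}$ is compact in $L^\infty(\Om)$ by \eqref{comp}. Since $\partial_u\tilde f$ is uniformly continuous on bounded sets,
\[
\mathcal K=\Big\{\int_0^1\partial_u\tilde f\big(\cdot,\tau v+(1-\tau)v'\big)\,d\tau:\ v,v'\in\mathcal C\Big\}
\]
is compact in $L^\infty(\Om)$ as well. Take $K,\ep,w$ and $s$ from Lemma \ref{cone}, with $s$ so large that $s\ge K+\gamma+w+\lambda_1$ and
\[
\log(r_2/r_1)\ge1/\ep,\qquad\text{where}\quad r_1=R(s-w)^{-3/4},\quad r_2=R(s+w)^{-5/8}.
\]
Let $n$ be the number of eigenvalues below $s$, so that $J=Q-P$.

Let $\zeta$ be the continuous function on $[0,\infty)$ which is $1$ on $[0,r_1]$, is $0$ on $[r_2,\infty)$, and is affine in $\log r$ in between. Let $\pi$ be the nearest point projection of $L^2(\Om)$ onto the closed convex set $\mathcal B\cap\ker E_{s,w}$; it is $1$-Lipschitz. Writing $u_0=E_{s,w}u$ and $u_1=u-u_0$, we define
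\[
W(u)=\zeta(\|u_0\|)u_0+\pi(u_1),\qquad F(u)=\tilde f(\cdot,W(u)).
\]
If $u\in\mathcal B$, then $\|u_0\|\le r_1$ and $u_1\in\mathcal B$, so $W(u)=u$. For every $u$ we have $\|L^{5/8}W(u)\|\le(s+w)^{5/8}r_2+R=2R$, so $W(u)\in\mathcal C$. In particular $b=\sup\|F\|$ is finite.

For $0<\varrho'\le\varrho$ we have
\[
\varrho'|\zeta(\varrho)-\zeta(\varrho')|\le\ep\varrho'\log(\varrho/\varrho')\le\ep(\varrho-\varrho').
\]
Hence, for $v=u-u'$ and $\chi=\zeta(\max\{\|u_0\|,\|u_0'\|\})$,
\[
F(u)-F(u')=V(\chi v_0+r),\qquad V\in\mathcal K,\quad \|r\|\le\ep\|v_0\|+\|v_1\| .
\]
Thus $F$ is Lipschitz with constant $3K$, and \eqref{prep} defines a continuous semiflow on $L^2(\Om)$. By maximal regularity, its solutions belong locally to $H^1_tL^2\cap L^2_tD(L)$ after the initial time.

Let $v$ be the difference of two solutions, and put $\mathcal V=\|Qv\|^2-\|Pv\|^2$. Lemma \ref{cone} gives
\begin{equation}\label{strong}
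\mathcal V'+2\alpha\mathcal V\le-\kappa\|v\|^2,\qquad \alpha(t)=s-\chi V_\Om\ge\gamma ,
\end{equation}
where $\alpha$ is continuous and depends on the two solutions.

\medskip

\emph{Step 2: the manifold.} Let $\mathcal M$ be the set of values $u(0)$ of those solutions of \eqref{prep} on $\R$ for which $Qu$ is bounded. By Duhamel's formula and $L\ge1$, such solutions satisfy $\|Qu\|\le b$. Properties (i) and (iii) are immediate.

For two such solutions, \eqref{strong} gives $\mathcal V(0)\le4b^2e^{-2\gamma T}$ for every $T>0$. Therefore $\|Qv(0)\|\le\|Pv(0)\|$. So $\mathcal M$ is the graph of a $1$-Lipschitz map on $P\mathcal M$.

It remains to see that $P\mathcal M$ contains every $\xi\in PL^2(\Om)$. Fix $T>0$. The solution with $u(-T)=p\in PL^2(\Om)$ satisfies $Pu(0)=e^{-TL}p+N(p)$, where $N$ is continuous and bounded. By Brouwer's theorem, the map $p\mapsto e^{TL}(\xi-N(p))$ has a fixed point. This gives a solution $u^T$ on $[-T,\infty)$ with $Qu^T(-T)=0$ and $Pu^T(0)=\xi$.

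By \eqref{smooth}, $\|L^{3/4}Qu^T\|\le Cb$. Solving the finite dimensional equation for $Pu^T$ backwards from $\xi$, we see that $Pu^T(-k)$ is bounded uniformly in $T>k$, for each $k\in\mathbb N$. So the family $u^T(-k)$ is precompact. A diagonal argument and continuous dependence give a solution on $\R$ with $Qu$ bounded and $Pu(0)=\xi$.

\medskip

\emph{Step 3: tracking.} Let $u$ solve \eqref{prep} on $[0,\infty)$. For $T>0$ let $\tilde u^T$ be a complete trajectory in $\mathcal M$ with $P\tilde u^T(T)=Pu(T)$. For $v=u-\tilde u^T$ we have $\mathcal V(T)\ge0$. Hence $\mathcal V\ge0$ on $[0,T]$, by \eqref{strong}. In particular
\[
\|Pv(0)\|\le\|Qv(0)\|\le\|u(0)\|+b .
\]
So $\tilde u^T(0)$ converges to a point of $\mathcal M$ along a sequence $T\to\infty$. Let $\tilde u$ be the solution issuing from this point, and now put $v=u-\tilde u$. Then $\mathcal V\ge0$ on $[0,\infty)$, and \eqref{strong} yields
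\[
\kappa\int_0^\infty e^{2\gamma t}\|v(t)\|^2dt\le\mathcal V(0)\le(\|u(0)\|+b)^2 .
\]
Finally, $\|v(t)\|\le e^{3K}\|v(t')\|$ whenever $0\le t'\le t\le t'+1$. Together with the last two displays, this proves (ii).
\end{proof}

\section{Application to unique continuation at infinity and to Floquet theory}

We now consider solutions $u\in C([0,\infty);L^2(\Om))$ of the linear equation
\begin{equation}\label{lin}
\partial_tu=\Delta u+V(z,t)u
\end{equation}
with Dirichlet or Neumann conditions. The potential is measurable and complex valued, and we assume that
\begin{equation}\label{K}
\{V(\cdot,t)\}_t\ \text{ is relatively compact in } L^\infty(\Om).
\end{equation}
This holds when $V$ is bounded and the functions $V(\cdot,t)$ have a common modulus of continuity.

Lax \cite{La} showed that arbitrarily large spectral gaps exclude superexponential decay for bounded perturbations. In dimension one, Floquet theory for \eqref{lin} was developed by Chow, Lu and Mallet-Paret \cite{CLM}. For the completeness problem in higher dimensions we refer to \cite[Chapter 5]{Ku}. The results below need no assumption on the gaps or on the size of $V$.

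\begin{thm}\label{uc}
Let $\Om$ be a polygon or an equidistributed domain, and let $V$ satisfy \eqref{K}. If $u$ solves \eqref{lin} and $\|u(t)\|=O(e^{-lt})$ as $t\to\infty$ for every $l>0$, then $u\equiv0$.
\end{thm}

\begin{proof}
Fix $0<t_1<t_2$. Let $\vartheta$ be smooth, with $\vartheta=0$ for $t\le t_1$ and $\vartheta=1$ for $t\ge t_2$. Apply \eqref{ce}, with the potential $V+1$, to $\vartheta(t)(1-\vartheta(t-j))u$, and let $j\to\infty$. The contribution of the second cutoff tends to zero by the decay of $u$. We obtain
\[
\|e^\varphi u\|_{L^2(\Om\times(t_2,\infty))}\le C\|e^\varphi u\|_{L^2(\Om\times(t_1,t_2))}
\]
for arbitrarily large $s$, with $C$ independent of $s$. The function $\varphi(t)-st$ is locally bounded and does not depend on $s$. Letting $s\to\infty$ gives $u=0$ for $t>t_2$. Since $t_2>0$ is arbitrary, $u\equiv0$.
\end{proof}

\begin{cor}
Assume in addition that $V$ is periodic in $t$, and let $\mathcal U$ be the period map of \eqref{lin}. The root vectors of $\mathcal U$ belonging to nonzero eigenvalues, that is, the initial data of the Floquet solutions, span a dense subspace of $L^2(\Om)$.
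\end{cor}

\begin{proof}
The operator $\mathcal U$ is compact. The orthogonal complement $\mathcal N$ of these root vectors is invariant under $\mathcal U^*$. Suppose that $\psi\in\mathcal N$ and $\mathcal U^*\psi=\bar\mu\psi$ with $\mu\ne0$. Then $\psi$ is orthogonal both to the root space of $\mu$ and to the range of $\mathcal U-\mu$. These two spaces span $L^2(\Om)$, so $\psi=0$. Thus the compact operator $\mathcal U^*|_{\mathcal N}$ has spectral radius zero.

Now $\mathcal U^*$ is the period map of \eqref{lin} with the potential $\overline{V(z,-t)}$. So every solution of that equation which starts in $\mathcal N$ decays faster than any exponential. By Theorem \ref{uc}, $\mathcal N=\{0\}$.
\end{proof}

\begin{thebibliography}{KLSZ}

\bibitem[BM]{BM} A. Banerjee and A. Mallick, \emph{On the strong unique continuation property of a degenerate elliptic operator with Hardy-type potential}, Ann. Mat. Pura Appl. 199 (2020).

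\bibitem[CLM]{CLM} S.-N. Chow, K. Lu and J. Mallet-Paret, \emph{Floquet theory for parabolic differential equations}, J. Differential Equations 109 (1994).

\bibitem[CFS]{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.

\bibitem[D]{D} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.

\bibitem[EKZ]{EKZ} A. Eden, V. Kalantarov and S. Zelik, \emph{Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors}, Russian Math. Surveys 68 (2013).

\bibitem[FST]{FST} C. Foias, G. R. Sell and R. Temam, \emph{Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations 73 (1988).

\bibitem[Fo]{Fo} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. 146 (1997).

\bibitem[GS]{GS} N. Garofalo and Z. Shen, \emph{Carleman estimates for a subelliptic operator and unique continuation}, Ann. Inst. Fourier 44 (1994).

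\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).

\bibitem[GK]{GK} V. Guillemin and D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980).

\bibitem[HT]{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013).

\bibitem[KMS]{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem[KLSZ]{KLSZ} A. Kostianko, X. Li, C. Sun and S. Zelik, \emph{Inertial manifolds via spatial averaging revisited}, SIAM J. Math. Anal. 54 (2022).

\bibitem[Ku]{Ku} P. Kuchment, \emph{Floquet Theory for Partial Differential Equations}, Birkh\"auser, 1993.

\bibitem[Kw]{Kw} H. Kwean, \emph{An extension of the principle of spatial averaging for inertial manifolds}, J. Austral. Math. Soc. Ser. A 66 (1999).

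\bibitem[La]{La} P. D. Lax, \emph{A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. 9 (1956).

\bibitem[MS]{MS} J. Mallet-Paret and G. R. Sell, \emph{Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. 1 (1988).

\bibitem[MSS]{MSS} J. Mallet-Paret, G. R. Sell and Z. Shao, \emph{Obstructions to the existence of normally hyperbolic inertial manifolds}, Indiana Univ. Math. J. 42 (1993).

\bibitem[MR]{MR} J. Marklof and Z. Rudnick, \emph{Almost all eigenfunctions of a rational polygon are uniformly distributed}, J. Spectr. Theory 2 (2012).

\bibitem[O]{O} OpenAI, preprint on the ergodicity of triangular billiards with an irrational angle, 2026 (cited from memory, for attribution only).

\bibitem[Pa]{Pa} Y. Pan, \emph{Unique continuation for Schr\"odinger operators with singular potentials}, Comm. Partial Differential Equations 17 (1992).

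\bibitem[PU]{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005).

\bibitem[Ri]{Ri} I. Richards, \emph{On the gaps between numbers which are sums of two squares}, Adv. Math. 46 (1982).

\bibitem[Ze]{Ze} S. Zelditch, \emph{Quantum transition amplitudes for ergodic and for completely integrable systems}, J. Funct. Anal. 94 (1990).

\bibitem[ZZ]{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996).

\bibitem[Z1]{Z1} S. Zelik, \emph{Inertial manifolds and finite-dimensional reduction for dissipative PDEs}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).

\bibitem[Z2]{Z2} S. Zelik, \emph{Attractors. Then and now}, Russian Math. Surveys 78 (2023).

\bibitem[Zw]{Zw} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

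\end{thebibliography}

\end{document}
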